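# Convergence and the Gamma conjecture for blow-ups, projective bundles and orbifold spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the formal decompositions of the quantum connection of a blow-up (Iritani) and of a projective bundle (Iritani–Koto) are analytic whenever the quantum cohomology on either side converges. Under the Gamma-integral structure they are induced by mutations of Orlov's semiorthogonal decompositions. Hence Gamma conjecture II is preserved by both constructions. It holds for all rational surfaces, for complete flag varieties of types A and C, and for $\overline M_{0,n}$. Convergence of quantum cohomology is a birational invariant in dimension at most four. The same method proves convergence and Gamma conjecture II for every orbifold sphere, including those of general type.

## 1. Introduction

Amorim, Cho, Hong and Lau [ACHL] identify the big quantum cohomology ring of a sphere with three orbifold points with a Jacobian ring over the Novikov field. They stress that mirror symmetry should describe the whole Frobenius manifold, and that in general type it is mostly conjectural.

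Dubrovin's conjecture [Du], refined as Gamma conjecture II [GGI, CDG], is such a description. It expresses the monodromy data, which determine the Frobenius manifold, through the derived category. We prove it for all orbifold spheres. An orbifold point is a weighted blow-up in codimension one, and our method also applies to blow-ups and projective bundles in every dimension.

### 1.1. The conjectures

Let $Y$ be a smooth complex projective variety or an orbifold sphere. Let $H(Y)$ be its even (Chen–Ruan) cohomology, and $K(Y)$ its topological $K^0$ modulo torsion. Write $\tau=\tau^0 1+\sigma+\tau'\in H(Y)$ with $\sigma\in H^2(Y)$. With Novikov variables set to $1$, the quantum product is a series
$$\star_\tau=\sum_{d,\nu}F_{d,\nu}\,e^{\sigma\cdot d}\,\tau'^{\,\nu}.$$
We call $Y$ **convergent** if $\|F_{d,\nu}\|\le C^{1+|d|+|\nu|}$ for some $C$. Let $\Omega_Y$ be the interior of the set of absolute convergence. It is connected, since one can scale $\tau'$ to $0$ and the slice $\tau'=0$ is convex.

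The quantum connection is
$$\nabla_a=\partial_a+z^{-1}\,a\star_\tau,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}E\star_\tau+\mu ,$$
with $E$ the Euler field and $\mu$ the grading operator. Its descendant fundamental solution $\mathsf L(\tau,z)\sim e^{-\sigma/z}$ converges on $\Omega_Y\times\mathbb C^\times$, because the large radius limit is a regular singularity. Iritani's flat sections [I2] are
$$\mathcal Z_Y(F)=\mathsf L\,z^{-\mu}z^{c_1(Y)}\,\mathsf G_Y(F),\qquad \mathsf G_Y(F)=(2\pi)^{-\dim Y/2}\,\widehat\Gamma_Y\,(2\pi\mathrm i)^{\deg/2}\mathrm{ch}(F).$$
They identify $K(Y)_{\mathbb C}$ with the space of flat sections, and
$$\big(\mathcal Z_Y(F)(e^{-\pi\mathrm i}z),\,\mathcal Z_Y(F')(z)\big)=\chi(F,F').\tag{1.1}$$

A phase $\phi\in\mathbb R$ is *admissible* if $e^{\mathrm i\phi}$ is parallel to no nonzero difference of eigenvalues of $E\star_\tau$. We write $S_\phi$ for a small sector $|\arg z-\phi|<\pi/2+\eta$, with $\eta>0$. Each of the following properties **includes convergence**.

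- $\Gamma_{\rm II}$: At some $\tau\in\Omega_Y$ the eigenvalues $u_j$ of $E\star_\tau$ are distinct. For an admissible $\phi$ there is a full exceptional collection $(E_j)$, ordered by decreasing $\mathrm{Im}(e^{-\mathrm i\phi}u_j)$, such that $e^{u_j/z}\mathcal Z_Y(E_j)$ tends to the $j$-th normalized idempotent as $z\to0$ in $S_\phi$.
- $\Gamma_{\rm II}^{\rm top}$: The same holds with classes $E_j\in K(Y)$.
- $\Gamma_{\rm III}$: For $\tau$ in a nonempty open subset of $\Omega_Y$, the connection is of exponential type at $z=0$, and its Stokes decompositions (§2) come from decompositions of the lattice $K(Y)$.

By (1.1), $\Gamma_{\rm II}$ implies that the Stokes matrix is $\chi(E_i,E_j)$. Property $\Gamma_{\rm III}$ needs no semisimplicity. It is the topological conjecture of Sanda–Shamoto and Galkin [SaSh; I4, §2.4], taken at generic $\tau$.

### 1.2. Previous results

Gamma conjecture II was known for projective spaces and Grassmannians [GGI], toric Fano manifolds [FZ] and quadrics [HK]. In 2026 it was proved for del Pezzo surfaces [HKLS1], Milnor hypersurfaces [HKLS2] and one projective bundle over a quadric [Li].

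Iritani [I5] and Iritani–Koto [IK] constructed *formal* decompositions for blow-ups and projective bundles. Their analyticity and their compatibility with Orlov's decompositions were conjectured in [I3, I4] and [IK, Remark 1.11]. The bundle case is recorded as open in [HKLS2].

Several partial results were known. Iritani [I3] treated weak Fano toric blow-ups. Koto [Ko] proved convergence for split toric bundles over a convergent base. Milanov–Xia [MX] studied reflection vectors for blow-ups of a point. Shen–Shoemaker [ShSh] proved an asymptotic compatibility for the part of quantum cohomology that counts only contracted curves.

For orbifold spheres, Ke [Ke] proved formal semisimplicity. With three orbifold points, the Frobenius structure was identified with that of a cusp polynomial [IST]. The Stokes matrix [IT] and the Gamma structure [MST] were determined in the Fano case. I know of no earlier proof of $\Gamma_{\rm II}$ for negative Euler characteristic.

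### 1.3. New results

Consider two situations, with $r\ge2$.

- **(P)** $Y=\mathbb P(V)$ for any rank $r$ vector bundle $V$ on $Z$. The *pieces* $Y_i$ are $r$ copies of $Z$.
- **(B)** $Y=\mathrm{Bl}_ZX$, with $Z$ smooth and connected of codimension $r$. The *pieces* $Y_i$ are $X$ and $r-1$ copies of $Z$.

No positivity or semisimplicity is assumed.

**Theorem A.** *In cases (P) and (B), $Y$ is convergent if and only if all $Y_i$ are. In that case:*

1. *The formal change of variables of [I5, IK] converges on a nonempty open subset of $\Omega_Y$. There, for a suitable phase $\phi$, the formal decomposition is the asymptotic expansion on $S_\phi$ of an analytic isomorphism $\Psi^\phi$ of quantum connections.*
2. *There is a mutation $D^b(Y)=\langle\Phi_1'D^b(Y_1),\dots,\Phi'_\ell D^b(Y_\ell)\rangle$ of Orlov's decomposition such that*
$$\Psi^\phi\,\mathcal Z_Y(\Phi_i'F)=\mathcal Z_{Y_i}(F)\qquad\text{for all }F\in K(Y_i).$$
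3. *If all $Y_i$ satisfy $\Gamma_{\rm II}$, so does $Y$. Each of $\Gamma_{\rm II}^{\rm top}$ and $\Gamma_{\rm III}$ holds for $Y$ if and only if it holds for all $Y_i$.*

**Theorem B.** *Every orbifold sphere $\mathbb P^1_{a_1,\dots,a_n}$ satisfies $\Gamma_{\rm II}$.*

**Corollary C.**

1. *$\Gamma_{\rm II}$ holds for all smooth projective rational surfaces, for blow-ups of $\mathbb P^n$ at any finite set of points, and for $\overline M_{0,n}$. It holds for all towers of projective bundles over a point, including Bott–Samelson varieties and complete flag varieties of types A and C.*
2. *$\Gamma_{\rm II}^{\rm top}$ holds for all smooth projective toric varieties and all $G/P$ of types A and C.*
3. *Convergence and $\Gamma_{\rm III}$ are birational invariants of smooth projective varieties of dimension at most four. In particular, both hold for all rational threefolds and fourfolds.*

The main new tool is Theorem 3.2: convergence survives gauge transformations that diverge in $z$. It reduces the problem to a Mellin–Barnes computation on the boundary of the Kähler moduli space.

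The method has several antecedents. Gluing by a Riemann–Hilbert problem was proposed by Iritani [I3], and Cotti [Co] used such a problem to prove convergence at semisimple points. Formal reconstruction by Birkhoff factorization appears in [HYZZ, I5]. Our boundary computation is close to that of [ShSh].

## 2. Preliminaries

A connection $z\partial_z-U(z)/z$ on a disc is of *exponential type* if it is isomorphic over $\mathbb C[[z]]$ to a sum of regular singular connections twisted by $e^{-u/z}$. Here $u$ runs over the eigenvalues of $U(0)$. We use four standard facts.

**(F1)** A formal isomorphism between convergent connections of exponential type has, for admissible $\phi$, a unique *lift*: a flat isomorphism on $S_\phi$ asymptotic to it. This is the Hukuhara–Turrittin theorem [HS, §8].

**(F2)** Lifting the formal decomposition gives the *Stokes decomposition* $K(Y)_{\mathbb C}=\bigoplus_uK_u^\phi$. A nonzero section in $K_u^\phi$ has size $|e^{-u/z}|$ on $S_\phi$, up to powers of $|z|$. Evaluating (1.1) on the ray $\theta=\phi+\pi/2$ gives
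$$\chi(K_u^\phi,K_{u'}^\phi)=0\quad\text{if }\ \mathrm{Re}(ue^{-\mathrm i\theta})<\mathrm{Re}(u'e^{-\mathrm i\theta}).\tag{2.1}$$
So the decomposition is determined by $\chi$ and the growth filtration on that ray. Changing $\phi$ changes it by mutations. As $\chi$ is unimodular, its integrality is independent of $\phi$ [SaSh; I4, §2].

**(F3)** A flat connection of this shape with parameters splits formally in $z$, according to the distinct eigenvalues of the leading term at the base point. The summands are orthogonal for a flat pairing [Sa, II.5; HYZZ].

**(F4)** If $\Gamma_{\rm II}$ or $\Gamma_{\rm II}^{\rm top}$ holds, it holds at all points of $\Omega_Y$ with distinct eigenvalues and for all admissible phases. The collection changes by mutations [GGI, Remark 4.6.3; GI, Remark 4.13].

**Lemma 2.1.** *If $\Gamma_{\rm III}$ holds, it holds on the whole connected dense open set $\Omega_Y^\circ$ where the number of distinct eigenvalues is maximal.*

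*Proof.* Locally on $\Omega^\circ_Y$, split by (F3) and twist away the eigenvalue of each block. By the Gérard–Levelt criterion, a block $\Lambda$ of rank $b$ is regular singular exactly when $\nabla_{z\partial_z}^k\Lambda\subset z^{1-b}\Lambda$ for all $k$. These are analytic equations in $\tau$, so exponential type propagates.

For a nonzero flat section $y$, the rate $\lim|z|\log\|y\|$ on a ray $\theta$ is one of the numbers $-\mathrm{Re}(ue^{-\mathrm i\theta})$. By Grönwall's inequality it is locally Lipschitz in $\tau$, uniformly in $y$. Hence the growth filtration on a generic ray is locally constant. Now apply (F2). ∎

**Lemma 2.2** (Barnes). *Let $\varepsilon\in\{0,1\}$, $m=r-\varepsilon\ge1$, $l\ge0$ and $\lambda>0$. The integral*
$$I_l(\lambda;\delta)=\frac1{2\pi\mathrm i}\int w^l\,\frac{\prod_{j=1}^r\Gamma(w+\delta_j)}{\Gamma(1+w)^\varepsilon}\,\lambda^{-mw}\,dw,$$
*over a vertical line to the right of all poles, equals the sum of its residues. As $\lambda\to+\infty$, uniformly for bounded $\delta\in\mathbb C^r$,*
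$$I_l=(2\pi)^{\frac{m-1}2}m^{-\frac12}\,\lambda^{\,l+\sum\delta_j-\varepsilon-\frac{m-1}2}\,e^{-m\lambda}\,\big(1+O(\lambda^{-1})\big).$$

*Proof.* Both statements follow from Stirling's formula. For the first, move the contour to the left. For the second, put $w=\lambda(1+\mathrm iy)$. The integrand is
$$(2\pi)^{m/2}\,w^{l+\sum\delta_j-\varepsilon-m/2}\,e^{m(w\log(w/\lambda)-w)}\,(1+O(w^{-1})).$$
The exponent has real part $m\lambda\big(\tfrac12\log(1+y^2)-y\arctan y-1\big)$, with a unique nondegenerate maximum at $y=0$. Laplace's method applies. ∎

By uniformity, we may expand in $\delta$ and substitute Chern roots.

## 3. A summation theorem

Let $x=(s,t_1,\dots,t_n)$. A **family** on a vector space $H$ is a flat connection
$$\nabla=d+\frac1z\Big(A_0\frac{ds}s+\sum_aA_a\,dt_a\Big)+\Big(\mu-\frac Uz\Big)\frac{dz}z,$$
where $\mu$ is constant, $A_0,A_a,U\in\mathrm{End}(H)[[x,z]]$, and $N=A_0|_{x=0}$ is a constant nilpotent matrix. It is **normal** if $A_0,A_a,U$ do not depend on $z$, and **convergent** if these series converge.

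The **central connection** is $\nabla_{z\partial_z}|_{x=0}$. Together with the term $N\,ds/(sz)$ it defines a flat connection $\nabla^c$. An **isomorphism** of families is an invertible flat matrix $\Psi$ over $\mathbb C[[x,z]]$. We put $\Psi_0=\Psi|_{x=0}$.

**Lemma 3.1.** *There is a unique $L\in\mathrm{End}(H)((z))[[x]]$ with $L|_{x=0}=1$ and $\nabla\circ L=L\circ\nabla^c$. For a normal family, $L-1$ involves only negative powers of $z$. For a convergent family, $L$ is holomorphic for small $x$ and small $z\neq0$, and for some $C,\kappa>0$,*
$$\|L^{\pm1}(x,z)\|\le2\exp\big(C|x|^\kappa/|z|\big).\tag{3.1}$$

*Proof.* Decompose $A_0+\sum t_aA_a=N+\sum_{j\ge1}B_j$ and $L=\sum L_k$ by degree in $x$. The equation along the radial vector field is
$$(k+z^{-1}\mathrm{ad}N)L_k=-z^{-1}\sum_{j=1}^kB_jL_{k-j}.$$
The operator on the left is invertible for $k\ge1$, so this determines $L$. In the new gauge the radial component is $N/z$. Flatness and the same invertibility force the other components to be those of $\nabla^c$. The claim for normal families is clear from the recursion.

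In the convergent case, choose $R$ with $\|B_j\|\le R^j|x|^j$, and $\nu\geq1$ with $(\mathrm{ad}N)^\nu=0$. Put $b_k=\max_{j\le k}(2R)^{-j}\sup_{|x|\le1}\|L_j\|$. The recursion gives
$$b_k\le b_{k-1}\max\Big(1,\frac C{k|z|}\Big)^\nu,\qquad\text{so}\qquad b_k\le\max_{l\le k}\Big(\frac{(C/|z|)^l}{l!}\Big)^\nu .$$
If $h=4R|x|\le1$, then
$$\|L_k(x,z)\|\le2^{-k}h^kb_k\le2^{-k}\exp\big(\nu Ch^{1/\nu}/|z|\big).$$
Sum over $k$. For $L^{-1}$, use the dual family. ∎

The same uniqueness argument shows that every isomorphism, formal or sectorial in $z$, satisfies
$$\Psi L=L'\Psi_0.\tag{3.2}$$

**Theorem 3.2.** *Let $\Psi:\nabla\to\nabla'$ be an isomorphism of normal families. Suppose that $\nabla'$ is convergent and its central connection is of exponential type. Then $\nabla$ is convergent.*

*Moreover, let $\phi$ be admissible for the central connection. There is a holomorphic flat isomorphism $\Psi^\phi$ on $\{|x|<\delta\}\times S_\phi$, asymptotic to $\Psi$ uniformly in $x$.*

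*Proof.* **Step 1: extend the Stokes automorphism.** Put $S_+=S_\phi$ and $S_-=S_{\phi+\pi}$. Choose them so that $\mathrm{Re}((u-u')/z)\ne0$ on the closed angles of $S_+\cap S_-$, for all distinct exponents $u,u'$. Let $\Psi_0^\pm$ be the lifts of $\Psi_0$.

These lifts intertwine $N$ and $N'$. Indeed, $(N'\Psi_0^\pm-\Psi_0^\pm N)/z$ is flat and asymptotic to zero on $S_\pm$, so it vanishes by uniqueness in (F1).

On $S_+\cap S_-$ put $G_0=\Psi_0^+(\Psi_0^-)^{-1}$. It is a flat automorphism of $\nabla'^c$ asymptotic to $1$. Exponential type gives $G_0-1=O(e^{-2c/|z|})$ for some $c>0$. Then
$$G=L'G_0L'^{-1}$$
is a flat automorphism of $\nabla'$. By (3.1), $G-1=O(e^{-c/|z|})$ uniformly for small $x$.

**Step 2: glue.** Put $J=(\Psi_0^+)^{-1}G\Psi_0^-$. Since $J|_{x=0}=1$, the Schwarz lemma gives $J-1=O(|x|e^{-c/|z|})$.

Take a partition of unity $\rho_++\rho_-=1$ subordinate to $S_\pm$ and depending only on $\arg z$. For $g$ holomorphic on $S_+\cap S_-$ with $\sup e^{c/|z|}\|g\|<\infty$, put
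$$P^\pm g=\pm\rho_\mp g-\frac1\pi\iint_{S_+\cap S_-}\frac{g(w)\,\bar\partial\rho_-(w)}{z-w}\,dA(w).$$
Then $P^\pm g$ is holomorphic on $S_\pm$, and $P^+g-P^-g=g$. Since $\bar\partial\rho_-=O(|w|^{-1})$, the operators $P^\pm$ are bounded into $H^\infty(S_\pm)$. The identity
$$\frac1{z-w}=-\sum_{k<M}\frac{z^k}{w^{k+1}}+\frac{z^M}{w^M(z-w)}$$
shows that $P^\pm g$ have a common asymptotic expansion, with remainders controlled by the norm of $g$.

For small $x$, a Neumann series in $H^\infty(S_-)$ now solves
$$W^\pm=1+P^\pm\big((J-1)W^-\big).$$
The solutions are holomorphic in $x$, equal $1+O(|x|)$, and satisfy $W^+=JW^-$. Thus $\Xi^\pm=\Psi_0^\pm W^\pm$ satisfy $\Xi^+=G\Xi^-$. They have a common uniform expansion $\widehat\Xi$ with $\widehat\Xi|_{x=0}=\Psi_0$.

The two connections $(\Xi^\pm)^{-1}\nabla'\Xi^\pm$ agree on the overlap. Use the frame $s\partial_s,\partial_{t_a},z\partial_z$. By Cauchy's estimates on smaller sectors, $z$ times each connection matrix is bounded, so it extends holomorphically to $z=0$. We obtain a convergent family $\nabla''$ with $\nabla''^c=\nabla^c$.

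**Step 3: compare with $\nabla$.** The map $\Theta=\widehat\Xi^{-1}\Psi$ is an isomorphism $\nabla\to\nabla''$ with $\Theta|_{x=0}=1$. By (3.2),
$$L''=\Theta L.$$
Here $\Theta$ has only nonnegative powers of $z$, and $L-1$ has only negative powers. Such a factorization is unique, by induction on the degree in $x$.

On a small circle $|z|=\rho$, the matrix $L''$ is holomorphic in $x$ and equals $1$ at $x=0$. The inverse function theorem in the Wiener algebra gives it a Birkhoff factorization that is holomorphic in $x$. By uniqueness, the Taylor series of the factors are $\Theta$ and $L$.

So $\Theta$ converges near $(x,z)=0$, and $L$ converges on that circle for small $x$. Hence the normal family $\nabla=L\nabla^cL^{-1}$ converges. Take $\Psi^\phi=\Xi^+\Theta$. ∎

## 4. From the boundary to the interior

Let $\omega$ be an integral nef class on $Y$, and let $\tau^\circ\in H(Y)$. Assume one of the following:

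- (a) $\omega$ is ample. We allow $Y$ to be a point.
- (b) $Y$ is a variety, $\tau^\circ=0$, and $c_1(Y)+M\omega$ is ample for some $M$.

Substitute $\tau=\omega\log s+\tau^\circ+t$ in the quantum connection, and call the result $\mathcal Q(Y)$.

**Lemma 4.1.** *$\mathcal Q(Y)$ is a normal family. It is convergent if and only if $Y$ is convergent. In that case $\tau\in\Omega_Y$ for small $x$ with $s\ne0$.*

*Proof.* Suppose $F_{d,\nu}\ne0$. In case (a), the dimension axiom gives $|d|+|\nu|\le C(1+\omega\cdot d)$, because all coordinates of $\tau'$ have nonzero weights of one sign. In case (b), it gives $|d|\le C(1+\omega\cdot d+|\nu|)$.

So in case (a), the coefficient of $s^k$ is a polynomial in $e^{\pm\sigma}$ and $\tau'$ of degree $O(1+k)$. In case (b), the coefficient of $s^k\tau'^\nu$ is a polynomial in $e^{\pm\sigma}$ of degree $O(1+k+|\nu|)$. The family is therefore defined. By the divisor axiom, $N=\omega\cup$.

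A Laurent polynomial of degree $O(l)$ that is bounded by $C^l$ on a fixed polydisc has coefficients bounded by $C'^l$. With Cauchy's estimates, this shows that convergence of $\mathcal Q(Y)$ implies convergence of $Y$. The converse and the last assertion follow by summing with the degree bounds above. ∎

Let $\mathcal Z^0_Y(F)$ be defined like $\mathcal Z_Y(F)$ at $\tau^\circ$, but counting only curves with $\omega\cdot d=0$. It solves the central connection. Since $\mathsf L\,s^{N/z}$ is a power series in $x$, uniqueness in Lemma 3.1 gives
$$\mathcal Z_Y(F)=L\,s^{-N/z}\,\mathcal Z_Y^0(F).\tag{4.1}$$

A **formal decomposition** of $Y$ is a pairing-preserving isomorphism $\Psi:\mathcal Q(Y)\to\bigoplus_{i=1}^\ell\mathcal Q(Y_i)$, over an invertible formal change of variables that fixes $s$ and the origin. We require that the $Y_i$ are varieties in case (a), and that the $H^0$-components $u_i$ of their base points $\tau_i^\circ$ are distinct. Then
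$$\mathcal Z^0_{Y_i}(F)=e^{-\tau_i^\circ/z}z^{-\mu}z^{c_1(Y_i)}\mathsf G_{Y_i}(F),$$
so both central connections are of exponential type.

Fourier–Mukai functors act on topological $K$-theory, compatibly with composition and adjunction. We say that $\Phi_i:D^b(Y_i)\to D^b(Y)$ **matches along** $\alpha\in\mathbb R$ if, on the ray $\arg z=\alpha$,
$$e^{u_i/z}\big(\Psi_0^\phi\,\mathcal Z_Y^0(\Phi_iF)-\mathcal Z_{Y_i}^0(F)\big)=O(z^\infty)\qquad\text{for all }F\in K(Y_i).$$
Here $\Psi_0^\phi$ is any lift whose sector contains the ray. The choice is irrelevant, since two lifts differ by $O(z^\infty)$. Equivalently, the difference in brackets lies in the summands $j$ with $\mathrm{Re}(u_je^{-\mathrm i\alpha})>\mathrm{Re}(u_ie^{-\mathrm i\alpha})$.

**Lemma 4.2.** *Suppose that $u_i=|u_i|e^{\mathrm i\alpha}$ has maximal modulus among the $u_j$, and that $\Phi_i$ matches along $\alpha$. Then it matches along every $\theta$ with $|\theta-\alpha|<\pi$.*

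*Proof.* No summand decays faster than the $i$-th on the ray $\alpha$. So $\Psi_0^\phi\mathcal Z^0_Y(\Phi_iF)=\mathcal Z^0_{Y_i}(F)$ exactly, for every admissible $\phi$ with $|\phi-\alpha|<\pi/2$. Some such $S_\phi$ contains the ray $\theta$. ∎

**Proposition 4.3.** *Let $Y$ have a formal decomposition. Let $\Phi_i$ be fully faithful Fourier–Mukai functors whose images, in some order, form a semiorthogonal decomposition of $D^b(Y)$. Suppose that all $\Phi_i$ match along $\theta$, and that $\phi=\theta-\pi/2$ is admissible. Then all conclusions of Theorem A hold for these data.*

*Proof.* **Convergence and (1).** Suppose one side converges, and pull the other side back to its coordinates. By Theorem 3.2 the pulled-back family converges. Its matrix of one-forms $A=A_0\,ds/s+\sum A_a\,dt_a$ sends the unit of each summand to $d\tau$, where $\tau$ is the parameter of that summand. So the change of variables converges, and so does its inverse. Hence the other side converges in its own coordinates. Lemma 4.1 and Theorem 3.2 give the claims.

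**(2).** Number the pieces so that $\mathrm{Re}(u_ie^{-\mathrm i\theta})$ decreases. Let $T:K(Y)_{\mathbb C}\to\bigoplus K(Y_i)_{\mathbb C}$ be the map on flat sections induced by $\Psi_0^\phi$. By (3.2) and (4.1), $\Psi^\phi$ induces the same map $T$ for all small $x$.

Matching says that
$$T\Phi_iF\in F+\bigoplus_{j<i}K(Y_j)_{\mathbb C}.$$
Therefore $W_i:=\sum_{j\le i}\Phi_jK(Y_j)_{\mathbb C}$ equals $T^{-1}\bigoplus_{j\le i}K(Y_j)_{\mathbb C}$.

Let $\mathcal T_i$ be the admissible subcategory generated by the images of $\Phi_1,\dots,\Phi_i$. Let $\Phi_i'$ be the right mutation of $\Phi_i$ through those $\Phi_j$, $j<i$, that stand to its right in the given decomposition. Then $\mathcal T_i=\langle\mathcal T_{i-1},\Phi_i'D^b(Y_i)\rangle$, and
$$\Phi_i'F\equiv\Phi_iF\pmod{W_{i-1}},\qquad\chi(\Phi_i'F,W_{i-1})=0.$$
These two conditions determine the class, because $\chi$ is nondegenerate on $W_{i-1}$. By (2.1), $T^{-1}F$ also satisfies them. Hence $T\Phi_i'F=F$. In particular, $T$ identifies the lattices $K(Y)$ and $\bigoplus K(Y_i)$.

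**(3).** Fix a small $s\ne0$. The map $t\mapsto(\tau_i)_i$ is locally biholomorphic. By (F4) and Lemma 2.1, we may test each property, on either side, at generic small $t$.

The eigenvalues for $Y_i$ lie near $u_i$. The matrix $\Psi|_{z=0}$ is an isometry that intertwines the Euler multiplications. So the eigenvalues for $Y$ are distinct exactly when those for every $Y_i$ are. In that case $\Psi|_{z=0}$ matches the normalized idempotents, which are the unit eigenvectors. Exponential type holds on one side exactly when it holds on the other, since $\Psi$ is a formal isomorphism.

Choose $\phi'$ close to $\phi$ and admissible at this point. By uniqueness of lifts, $\Psi^\phi$ identifies the Stokes decompositions for $\phi'$. In the semisimple case it also identifies the normalized asymptotic bases. Since $T$ identifies the lattices, both equivalences follow.

Finally, if $(E_{i,b})_b$ realizes $\Gamma_{\rm II}$ for $Y_i$, then $(\Phi_i'E_{i,b})_{i,b}$ is a correctly ordered full exceptional collection realizing it for $Y$. ∎

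## 5. Proof of Theorem A

In case (P), put $\varepsilon=0$ and $D=Y$. Twist $V$ so that $V^\vee$ is globally generated, as [IK] requires. In case (B), put $\varepsilon=1$ and $V=N_{Z/X}$. Let $f:Y\to X$ be the blow-down, $D$ the exceptional divisor, and $\mathcal O(1)=\mathcal O(-D)$.

In both cases we have maps $\pi:D=\mathbb P(V)\to Z$ and $\jmath:D\to Y$. Put $m=r-\varepsilon$ and $p=c_1(\mathcal O(1))$, and let $\delta_j$ be the Chern roots of $V$. Define
$$\Phi_k(F)=\jmath_*(\pi^*F\otimes\mathcal O(k)),\qquad -m\le2k+\varepsilon<m.$$
By Orlov's theorem [Or] and Serre duality, these $m$ functors, in increasing order of $k$, give a semiorthogonal decomposition. In case (B) one inserts $f^*$ after $\Phi_{-1}$.

### 5.1. The formal decomposition

Let $q$ be the Novikov variable of a contracted line. Let $Q$ be the Novikov variable of $Z$ in case (P), and of $X$ in case (B). Define $\lambda_k$ by
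$$m\log\lambda_k=\log q-\pi\mathrm i(2k+\varepsilon).$$

**Theorem 5.1** ([IK, Theorem 5.1]; [I5, Theorem 5.18], restated in [I6, §2]). *After an invertible formal change of variables, there is a pairing-preserving isomorphism between the quantum connection of $Y$ and the sum of those of the $Y_i$. It is defined over the graded completion $\mathbb C[z]((q^{-1/2m}))[[Q,\tau]]$.*

*Give $z$ degree $1$ and $q$ degree $m$. The change of variables is homogeneous, and the isomorphism has degree zero when cohomology is graded by $\mu$. At $Q=\tau=0$, the parameters of the pieces and the components of the isomorphism satisfy*
$$\tau_k(q)=m\lambda_k-c_1(V)\log\lambda_k+O(q^{-1/m}),$$
$$\Psi_k(q,z)\,\jmath_*\pi^*\gamma=(-\mathrm i)^\varepsilon m^{-\frac12}\lambda_k^{-\frac{m-1}2}\big(\gamma+O(q^{-1/m})\big),\tag{5.1}$$
*and, in case (B),*
$$\tau_X(q)=O(q^{-1}),\qquad\Psi_X(q,z)f^*a=a+O(q^{-1}).\tag{5.2}$$

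We have made four harmless changes to the cited statements. We restricted to even cohomology. We included in $\tau_k$ the term $-c_1(V)(\log q)/m$, which the sources absorb into the Novikov variable. We changed the signs of some $\Psi_k$. We also chose other representatives of $k$ modulo $m$. This shifts $\tau_k$ by a multiple of $2\pi\mathrm i\,c_1(V)$ and leaves the connection unchanged. Our $\lambda_k$ is $\lambda_{-k}$ in [IK] and $-\lambda_k$ in [I5].

By homogeneity, each coefficient of a monomial in $Q,\tau$ is a power of $q$ times a power series in $zq^{-1/m}$. We may therefore set $\log q=0$ and $Q^d=s^{\omega\cdot d}$, with $\omega$ ample on $Z$ or $X$. This gives a formal decomposition in the sense of §4. The variety $Y$ is in case (b), because $c_1(Y)$ is relatively ample. The exponents are
$$u_k=me^{\mathrm i\alpha_k},\qquad \alpha_k=-\pi(2k+\varepsilon)/m,$$
together with $u_X=0$ in case (B).

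Fix a generic $\theta\in(0,\pi/m)$. Then $|\theta-\alpha_k|<\pi$ for all our $k$. By Lemma 4.2 and Proposition 4.3, it suffices to prove that **$\Phi_k$ matches along $\alpha_k$, and $f^*$ matches along $\theta$.**

### 5.2. Flat sections on the boundary

Let $\mathsf M(q,z)$ be $\mathsf L^{-1}$ at $\tau=p\log q$, counting only contracted curves. The space $H(Y)$ is spanned by classes $a$ with $\jmath^*a=p^l\pi^*\gamma$ and $0\le l<r$. For these classes,
$$\mathsf M(q,z)a=q^{p/z}\Big(a+\jmath_*\sum_{d\ge1}q^d\,\frac{(p+dz)^l\,\big[\prod_{b=1}^{d-1}(-p-bz)\big]^\varepsilon}{\prod_j\prod_{b=1}^d(p+\delta_j+bz)}\,\pi^*\gamma\Big).\tag{5.3}$$

To see this, note that the nonconstant contracted stable maps form a bundle over $Z$. The sum is thus obtained from the equivariant theory of $\mathbb P^{r-1}$, or of $\mathcal O_{\mathbb P^{r-1}}(-1)$, by substituting the $\delta_j$. Givental's mirror theorem [Gi] gives the case $l=0$. Applying $zq\partial_q$ gives the other cases, because the sum stays $O(z^{-1})$ for $l<r$. Compare [ShSh, §4].

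For $\mathcal E\in K(Y)$, put $S(\mathcal E)=\mathsf M(q,1)^{-1}\mathsf G_Y(\mathcal E)$. By unitarity,
$$(a,S(\mathcal E))=(\mathsf M(q,-1)a,\mathsf G_Y(\mathcal E)).$$

**Lemma 5.2.** *As $\lambda=\lambda_k\to+\infty$,*
$$(a,S(\Phi_kF))=\mathrm i^\varepsilon m^{-\frac12}\lambda^{\,l-\varepsilon-\frac{m-1}2}e^{-m\lambda}\,\big(\gamma,\ (1+O(\lambda^{-1}))\,\lambda^{c_1(V)}\mathsf G_Z(F)\big).\tag{5.4}$$
*In case (B), as $q\to\infty$ with $|\arg q|\le\pi$,*
$$S(f^*F)=f^*\mathsf G_X(F)+O(|q|^{-1/2}).\tag{5.5}$$

*Proof.* Tensoring with $\mathcal O(k)$ replaces $\log q$ by $\log q-2\pi\mathrm ik$, so for (5.4) we may take $k=0$. Riemann–Roch and the reflection formula give
$$\mathsf G_Y(\jmath_*\pi^*F)=\mathrm i^\varepsilon(2\pi)^{-\frac{m-1}2}\,\jmath_*\Big(\pi^*\mathsf G_Z(F)\,\Big[\frac{e^{\pi\mathrm ip}}{\Gamma(1+p)}\Big]^\varepsilon\prod_j\Gamma(1+p+\delta_j)\Big).$$
Pair this with (5.3), using $\jmath^*\jmath_*=(-p)^\varepsilon$ and the identities
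$$\frac{\Gamma(1+y)}{\prod_{b=1}^d(y-b)}=y\,\Gamma(y-d),\qquad\prod_{b=0}^{d-1}(b-p)=(-1)^d\frac{\Gamma(1+p)}{\Gamma(1+p-d)},$$
$$\pi_*g(p)=\frac1{2\pi\mathrm i}\oint_{|p|=1/2}\frac{g(p)\,dp}{\prod_j(p+\delta_j)}.$$
With $w=p-d$, the $d$-th term gives the residues near $w=-d$ of the integrand in Lemma 2.2. Thus
$$(a,S(\Phi_0F))=\mathrm i^\varepsilon(2\pi)^{-\frac{m-1}2}\big(\gamma,\ I_l(\lambda_0;\delta)\,\mathsf G_Z(F)\big),$$
which proves (5.4).

For (5.5), read a series $g(p,\delta)$ divisible by $p$ as the class $\jmath_*(g/(-p))$. This convention respects products. Use the exact sequence
$$0\to T_Y\to f^*T_X\to\jmath_*(\pi^*V/\mathcal O(-1))\to0.$$
It gives $\mathrm{ch}(T_Y-f^*T_X)=(e^{-p}-1)+\sum_je^{\delta_j}(e^p-1)$. Hence
$$\widehat\Gamma_Y=h\cdot f^*\widehat\Gamma_X,\qquad h=\Gamma(1-p)\prod_j\frac{\Gamma(1+p+\delta_j)}{\Gamma(1+\delta_j)}.$$
Put
$$g_l(w)=w^l\,\Gamma(-w)\,q^{-w}\prod_j\frac{\Gamma(w+\delta_j)}{\Gamma(1+\delta_j)}.$$
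Then (5.3) gives
$$h\cdot\mathsf M(q,-1)a=a+\pi^*\gamma\cdot\Big(-p\prod_j(p+\delta_j)\sum_{d\ge0}g_l(p-d)-p^l\Big).$$
Push this forward by the residue formula. The term $p^l$ contributes zero because $l<r$. The other terms give all residues of $g_l$ in $\mathrm{Re}\,w<1/2$. Therefore
$$(a,S(f^*F))=(a,f^*\mathsf G_X(F))+\int_Z\gamma\,\mathsf G_X(F)|_Z\cdot\frac1{2\pi\mathrm i}\int_{\mathrm{Re}\,w=1/2}g_l(w)\,dw.$$
The last integral converges for $|\arg q|<(r+1)\pi/2$, and it is $O(|q|^{-1/2})$ for $|\arg q|\le\pi$. ∎

### 5.3. Matching

Homogeneity converts $z\to0$ into $q\to\infty$. Put $\log q=-m\log z$ and $\xi=c_1(Y)-mp$. The class $\xi$ is pulled back from the base. It equals $c_1(Z)+c_1(V)$ on $Z$, and $c_1(X)$ on $X$. We have
$$z^\mu\mathcal Z^0_Y(\mathcal E)=z^\xi S(\mathcal E),\qquad z^\mu\mathcal Z^0_{Y_i}(F)=z^\xi e^{-\tau_i(q)}\mathsf G_{Y_i}(F),$$
$$z^\mu\Psi_i(1,-z)z^{-\mu}=\Psi_i(q,-1).$$

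For a lift $\Psi_0^\phi$, write $\Psi_0^\phi\mathcal Z^0_Y(\mathcal E)=\sum_i\mathcal Z^0_{Y_i}(F_i)$ with $F_i\in K(Y_i)_{\mathbb C}$. The inverse of $\Psi_0(z)$ is the adjoint of $\Psi_0(-z)$. Hence
$$(a,z^\xi S(\mathcal E))=\sum_i\big(R_ia,\ z^\xi e^{-\tau_i(q)}\mathsf G_{Y_i}(F_i)\big),\tag{5.6}$$
where $R_i$ has asymptotic expansion $\Psi_i(q,-1)$.

First take $\mathcal E=\Phi_kF$ and $\arg z=\alpha_k$, so that $\lambda=\lambda_k\to+\infty$. By (5.4), $\mathcal Z_Y^0(\mathcal E)$ is bounded by $e^{-m\lambda}$ times a power of $\lambda$. Nonzero solutions in all other summands are exponentially larger. So $F_i=0$ for $i\ne k$.

Now put $a=\jmath_*\pi^*\gamma$, for which $\jmath^*a=(-p)^\varepsilon\pi^*\gamma$. The scalar factors in (5.1) and (5.4) agree, and (5.6) becomes
$$(1+O(\lambda^{-1}))\,z^\xi\lambda^{c_1(V)}\mathsf G_Z(F)=(1+O(\lambda^{-1}))\,z^\xi\lambda^{c_1(V)}\mathsf G_Z(F_k).$$
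The operator $z^\xi\lambda^{c_1(V)}$ and its inverse are polynomial in $\log\lambda$. Hence $F_k=F$, and $\Phi_k$ matches along $\alpha_k$.

Next take $\mathcal E=f^*F$ and $\arg z=\theta$, so that $|\arg q|<\pi$. By (5.5), $\mathcal Z_Y^0(\mathcal E)$ has moderate growth. So only $F_X$ and exponentially decaying summands occur in (5.6). Take $a$ pulled back from $X$, and compare (5.2) with (5.5). This gives $F_X=F$, so $f^*$ matches along $\theta$.

Theorem A follows. ∎

## 6. Proof of Theorem B

Let $\mathbb X=\mathbb P^1_{a_1,\dots,a_n}$, with all $a_i\ge2$. Let $f:\mathbb X\to\mathbb P^1$ be the coarse map, $D_i$ the orbifold points, and $P$ the class of an ordinary point. Write $1_{i,b}$ for the sector of age $b$ at $D_i$, with $1_{i,0}=1$, and put $x_i=1_{i,1/a_i}$.

For $0<b<1$ we have $(1_{i,b},1_{i,1-b})=1/a_i$. In the conventions of [I2], the coefficient of $1_{i,b}$ in $\sqrt{2\pi}\,\mathsf G_{\mathbb X}(\mathcal O(-kD_i))$ is $\Gamma(1-b)e^{2\pi\mathrm ikb}$.

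We construct a formal decomposition of $\mathbb X$ into $\mathbb P^1$ and $\sum(a_i-1)$ points. We take $\omega=P$ and $\tau^\circ=\sum c_ix_i$, with $c_i\ne0$.

### 6.1. The central algebra

Degree zero invariants with twisted insertions are local at the $D_i$. The mirror theorem for $[\mathbb C/\mu_{a_i}]$ [CCIT] gives the degree zero $J$-function
$$J=1+\sum_i\sum_{k\ge1}\frac{c_i^k}{k!\,z^k}\prod_{\substack{-k/a_i<b\le0\\ b+k/a_i\in\mathbb Z}}\Big(\frac P{a_i}+bz\Big)\,1_{i,\langle k/a_i\rangle}.\tag{6.1}$$
It satisfies
$$(z\partial_{c_i})^kJ=1_{i,k/a_i}+O(z^{-1})\quad(0<k<a_i),\qquad a_i(z\partial_{c_i})^{a_i}J+c_i\,z\partial_{c_i}J=P.$$
So at the origin of the family we have $x_i^{\star k}=1_{i,k/a_i}$ for $k<a_i$, and
$$a_ix_i^{\star a_i}+c_ix_i=P,\qquad x_i\star x_j=P\star x_i=P\star P=0\quad(i\ne j).$$
By a dimension count, these relations present the algebra.

Its spectrum consists of a double point at the origin and the reduced points $x_i^{a_i-1}=-c_i/a_i$ on the coordinate axes. Let $e$ be the idempotent of the double point. Then $e\star x_i=P/c_i$. The Euler field is
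$$E=\Big(2-\sum_i(1-a_i^{-1})\Big)P+\sum_i(1-a_i^{-1})c_ix_i.$$
Thus $E\star e=2P$, and the other eigenvalues satisfy $u^{a_i-1}=-(a_i-1)^{a_i-1}(c_i/a_i)^{a_i}$.

Put $m_i=a_i-1$. Choose generic numbers with $0<\beta_i<\theta<\min_j\pi/m_j$, and set $c_i=a_i(e^{\mathrm i\beta_i}/m_i)^{m_i/a_i}$. The nonzero eigenvalues are then the distinct numbers
$$u_{i,k}=e^{\mathrm i\alpha_{i,k}},\qquad\alpha_{i,k}=\beta_i-\pi(2k+1)/m_i,\qquad -m_i\le2k+1<m_i.$$
Moreover $|\theta-\alpha_{i,k}|<\pi$.

### 6.2. The formal decomposition

By (F3), $\mathcal Q(\mathbb X)$ splits into blocks of rank one and one block of rank two. We first normalize them at $x=0$.

A rank one block is gauge equivalent to $z\partial_z-u/z+g$ with $g$ constant. The flat nondegenerate pairing forces $g=0$, and we scale the generator to have norm $1$.

The rank two block contains $P$, since $\nabla_{z\partial_z}P=P/2$. Complete $P$ to a basis $v,P$ with $(v,P)=1$. Then $Nv=P$. Flatness of the pairing and $E\star e=2P$ give
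$$\nabla_{z\partial_z}v=-\tfrac12v+\big(-2z^{-1}+g(z)\big)P,\qquad g\in\mathbb C[[z]].$$
Adding $h(z)P$ to $v$ changes $g$ by $(z\partial_z+1)h$, so we can arrange $g=0$. Then $(v(-z),v(z))$ is killed by $z\partial_z+1$, so it vanishes. This identifies the block, with its pairing and residue, with the central connection of $\mathbb P^1$.

Extend these frames over $\mathbb C[[x,z]]$. In each block, factor the solution of Lemma 3.1 as $L=\Theta L^-$, order by order in $x$. Here $\Theta$ is regular at $z=0$, and $L^--1$ has only negative powers of $z$. The gauge transform
$$\Theta^{-1}\nabla\Theta=L^-\nabla^c(L^-)^{-1}$$
is normal, as one sees by comparing powers of $z$ on the two sides. With $A=A_0\,ds/s+\sum A_a\,dt_a$, its flatness equations include
$$dA=0,\qquad[A,U]=0,\qquad dU=A+[A,\mu].$$

In rank one, $A=dU$. This is the quantum connection of a point with parameter $U$.

In rank two, $\mu=\mathrm{diag}(-\frac12,\frac12)$, so $U_{21}$ is the constant $2$. The closed form $A_{21}$ equals $ds/s+d\sigma$ for a power series $\sigma$. We normalize it by $\sigma(0)=\sigma^\circ:=\sum\log c_i$. Since $A$ commutes with $U$, the form $A-\frac12A_{21}U$ is scalar. Therefore
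$$d(U_{11}-U_{22})=\tfrac12(U_{11}-U_{22})A_{21},\qquad dU_{12}=U_{12}A_{21}.$$
As $(se^\sigma)^{1/2}$ is not a power series, $U_{11}=U_{22}$. Also $U_{12}=2Cse^\sigma$ for a constant $C$. If $C=1$, this is the quantum connection of $\mathbb P^1$ at $U_{11}1+(\log s+\sigma)P$.

To find $C$, compute $\mathrm{tr}(A_0^2)$ at $t=0$ in two ways. The blocks give $2Cse^{\sigma^\circ}+O(s^2)$. On $\mathbb X$, the linear term is $2s$ times the degree one part of $(P\star P,P)$.

A degree one map needs an orbifold marking over every $D_i$. With insertions $x_i$, the dimension axiom then allows exactly one over each. The corresponding invariant is $\langle x_1,\dots,x_n\rangle_{0,n,1}=1$; see condition (vi) in the main theorem of [Sh]. So the linear term is $2s\prod c_i$, and $C=1$.

The resulting change of variables is invertible. The dimensions agree, and a vector in the kernel of its differential acts by zero in the central algebra, so it is zero. The pairing is preserved at $x=0$. By (3.2) and the unitarity of $L$ and $L'$, it is preserved for all $x$. We have a formal decomposition.

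### 6.3. Matching

Let $S_{i,k}=\mathcal O(-kD_i)|_{D_i}$, with $k$ in the range above. There is a semiorthogonal decomposition [GL]
$$D^b(\mathbb X)=\big\langle(S_{i,k})_{k<0},\ f^*D^b(\mathbb P^1),\ (S_{i,k})_{k\ge0}\big\rangle,$$
with $k$ increasing for each $i$.

Put $\zeta(\mathcal E)=(2\pi z)^{1/2}(1,\mathcal Z^0_{\mathbb X}(\mathcal E))$. The twisted components of $\mathcal Z_{\mathbb X}^0(\mathcal E)$ are obtained from $(1,\mathcal Z_{\mathbb X}^0(\mathcal E))$ by applying powers of $-z\partial_{c_i}$. The remaining component is
$$(P,\mathcal Z^0_{\mathbb X}(\mathcal E))=(z/2\pi)^{1/2}\,\mathrm{rk}\,\mathcal E.$$

Let $y_i=c_i^{a_i}z^{-m_i}$, and let $\gamma_E$ be Euler's constant. Pairing (6.1) with the Gamma class gives
$$\zeta(\mathcal O)=\Big(2-\sum_i(1-a_i^{-1})\Big)(\log z-\gamma_E)+\sum_i\sum_{k\ge1}\frac{(-1)^k\Gamma(k/a_i)}{a_i\,k!}\,y_i^{k/a_i}.$$
For $|\arg y|<(a_i+1)\pi/2$, define
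$$B_i(y)=\frac1{2\pi\mathrm i}\int_{\mathrm{Re}\,w=1/2}\Gamma(a_iw)\Gamma(-w)\,y^{-w}\,dw.$$
The residues at $w=-k/a_i$, $k\geq1$, give the series above. The residue at $0$ is $a_i^{-1}\log y+(1-a_i^{-1})\gamma_E$. Hence
$$\zeta(\mathcal O)=2(\log z-\gamma_E)-\sigma^\circ+\sum_iB_i(y_i).\tag{6.2}$$
For $\mathcal O(-kD_i)$, the same computation replaces $B_i(y_i)$ by its continuation $B_i(e^{-2\pi\mathrm ik}y_i)$.

**The points.** On the ray $\arg z=\alpha_{i,k}$, put $\lambda=u_{i,k}/(m_iz)>0$. Then $e^{-\pi\mathrm i(2k+1)}y_i=a_i^{a_i}\lambda^{m_i}$. Subtracting the formulas for $k$ and $k+1$ gives
$$\zeta(S_{i,k})=\int_{\mathrm{Re}\,w=1/2}\frac{\Gamma(a_iw)}{\Gamma(1+w)}\,(a_i^{a_i}\lambda^{m_i})^{-w}\,dw.$$
By Gauss's multiplication formula, this is a constant times $I_0(\lambda;\delta)$, with $r=a_i$, $\varepsilon=1$ and $\delta_j=(j-1)/a_i$. Derivatives in $c_i$ insert polynomials in $w$.

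By Lemma 2.2, $e^{u_{i,k}/z}\mathcal Z^0_{\mathbb X}(S_{i,k})$ therefore has moderate growth on this ray. All other summands are exponentially larger there. So a lift sends $\mathcal Z^0_{\mathbb X}(S_{i,k})$ to $C'e^{-u_{i,k}/z}$ in its own block. By (1.1), $C'^2=\chi(S_{i,k},S_{i,k})=1$. We choose the sign of the generator so that $C'=1$. Then $S_{i,k}$ matches along $\alpha_{i,k}$, and hence along $\theta$ by Lemma 4.2.

**The line.** On the ray $\arg z=\theta$ we have $|\arg y_i|<\pi$. So $B_i(y_i)$ and all $(y_i\partial_{y_i})^lB_i(y_i)$ are $O(|y_i|^{-1/2})$. Thus $\mathcal Z^0_{\mathbb X}(\mathcal O)$ has moderate growth. Up to exponentially small terms, a lift sends it to $\mathcal Z^0_{\mathbb P^1}(F)$ for some $F\in K(\mathbb P^1)_{\mathbb C}$.

Pairing with $P$ gives $\mathrm{rk}\,F=1$. Pairing with $1$ gives
$$\zeta(\mathcal O)=2(\log z-\gamma_E)-\sigma^\circ+2\pi\mathrm i\deg F+o(1).$$
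By (6.2), $\deg F=0$, so $F=\mathcal O$. The structure sheaf of an ordinary point has flat section $\mathrm i\sqrt{2\pi}\,z^{-1/2}P$ on both sides. Hence $f^*$ matches along $\theta$.

A point satisfies $\Gamma_{\rm II}$, and so does $\mathbb P^1$ by Theorem A. Proposition 4.3 now proves Theorem B. ∎

## 7. Proof of Corollary C

**(1)** Let $\mathcal C$ be the smallest class of varieties that contains a point and is closed under projective bundles and under blow-ups with centre in $\mathcal C$. By Theorem A, all its members satisfy $\Gamma_{\rm II}$. It contains the towers of projective bundles and their iterated point blow-ups, and hence all rational surfaces.

The class $\mathcal C$ is closed under products, by induction on the construction of one factor. Keel [Kee] obtains $\overline M_{0,n+1}$ from $\overline M_{0,n}\times\mathbb P^1$ by blowing up products of smaller spaces $\overline M_{0,k}$. So $\overline M_{0,n}\in\mathcal C$.

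**(2)** In types A and C, the map $G/B\to G/P$ is a tower of projective bundles. So $\Gamma_{\rm II}^{\rm top}$ descends to $G/P$ by Theorem A(3).

Equivariant weak factorization [AKMW] connects a smooth projective toric variety to $\mathbb P^n$ through smooth projective toric varieties, by blow-ups and blow-downs with toric centres. Apply Theorem A(3) and induction on dimension.

**(3)** Curves of positive genus and surfaces with nef canonical class have no genus zero invariants of nonzero degree. Their connections have a single exponent, so $\Gamma_{\rm III}$ holds trivially. Every other surface is an iterated point blow-up of such a surface, of $\mathbb P^2$, or of a projective bundle over a curve. By Theorem A, all varieties of dimension at most two satisfy $\Gamma_{\rm III}$.

Weak factorization [AKMW] connects two birational smooth projective varieties of dimension at most four through blow-ups and blow-downs with centres of dimension at most two. By Theorem A, each step preserves convergence and $\Gamma_{\rm III}$ in both directions. ∎
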